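\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}[lem]{Definition}
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newenvironment{proof}{\textbf{Proof.}}{\newline\hspace*{\fill}{$\Box$}\\}

\begin{document}
\title{The linear groups of finite asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated linear group has finite asymptotic
dimension exactly when the ranks of its free abelian subgroups are
bounded. This covers all such groups with no infinite order unipotents,
including the finitely generated subgroups of compact Lie groups, and all
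those of finite virtual cohomological dimension. The main step is a bound
on the asymptotic dimension of a group acting on a CAT(0) space, where the
space need not be locally compact and the action need not be proper or
cocompact.
\end{abstract}

\section{Introduction}

Finite asymptotic dimension is one of the strongest large scale finiteness
properties that a group can have. It implies the Novikov conjecture for
groups with a finite classifying space \cite{yu}, and it gives a coarse
embedding in a finite product of locally finite trees \cite{dr}. For linear
groups in positive characteristic it is automatic:

\begin{thm} (\cite{gty}; see also \cite{mat}) \label{gty}\\
Every finitely generated linear group over a field of positive
characteristic has finite asymptotic dimension.
\end{thm}

This fails in characteristic zero, because $\Z\wr\Z\leq GL(2,\R)$ contains
$\Z^r$ for every $r$. These subgroups can be taken to be unipotent, and for
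cohomological dimension that is the only obstruction. For a group $G$ of
matrices, let $h(G)\in\{0,1,\ldots,\infty\}$ be the supremum of the Hirsch
lengths of its finitely generated unipotent subgroups (which are nilpotent
by Kolchin's theorem).

\begin{thm} (Alperin and Shalen \cite{alsh}) \label{as}\\
A finitely generated linear group $G$ in characteristic zero has finite
virtual cohomological dimension if and only if $h(G)$ is finite.
\end{thm}

Button \cite{but} proposed that linear groups without infinite order
unipotents should behave like groups of non positive curvature, whatever
the characteristic. In positive characteristic he obtained a proper
semisimple action on a product of Bruhat--Tits buildings, and in
characteristic zero he established several algebraic consequences of such
an action. It is then natural to ask whether the large scale geometry in
Theorem \ref{gty} also survives in characteristic zero once the unipotent
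subgroups are restricted. We show that it does, and that these subgroups
determine the asymptotic dimension up to a bounded error.

\begin{thm} \label{main}
Let $A$ be a finitely generated integral domain and let $n\geq 1$. There is
a constant $C=C(A,n)$ such that every subgroup $G$ of $GL(n,A)$ satisfies
\[h(G)\leq\asdim G\leq h(G)+C.\]
\end{thm}

Consequently a finitely generated linear group has infinite asymptotic
dimension only if it contains $\Z^r$ for all $r$ (Corollary \ref{equiv}).
Gromov asked whether a group with a finite classifying space must have
finite asymptotic dimension. The answer is no in general \cite{sap}, but we
see here that it is yes for linear groups.

The closest earlier work is that of Matsnev \cite{mat}, who was also
motivated by asymptotic dimension. Assuming a bound on the unipotent
subgroups, he added symmetric spaces to the buildings used in \cite{alsh}
to construct a proper action on a CAT(0) space of finite asymptotic
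dimension. Douba \cite{dou} later obtained proper CAT(0) actions with good
control of translation lengths for unipotent free groups. As far as we are
aware, what these methods control is the stabiliser of a \emph{point} in
the product of buildings. To bound asymptotic dimension one must control
the set of all elements which move a point by at most a given distance.
The buildings are usually not locally finite, so this set is not a finite
union of cosets of stabilisers, and the example at the end of Section 4
shows that it can stay infinite when a symmetric space is included.

Section 2 contains our way of dealing with these sets. We prove in Theorem
\ref{cat} that, on any CAT(0) space, they have asymptotic dimension no
greater than that of the subgroups generated by elements of very small
displacement. For trees this is a theorem of Bell and Dranishnikov
\cite{bd2}, and we use their union theorems in the same way. The new point
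is an induction on the radius by means of midpoints. Section 3 gives the
algebra that we need, which is essentially that of \cite{alsh}, and in
Section 4 we prove Theorem \ref{main} and give applications. Our results do
not settle the other question discussed in \cite{but}, namely whether the
mapping class groups in genus at least 3 are linear.

\section{Groups acting on CAT(0) spaces}

A family of subsets of a metric space is {\bf $r$-disjoint} if points in
different members are more than $r$ apart. We have $\asdim Y\leq N$ if for
every $r>0$ the space $Y$ is covered by $N+1$ families, each $r$-disjoint,
whose members have uniformly bounded diameter. A countable group is given
any proper left invariant metric, the choice of which does not affect its
asymptotic dimension. We will use the following facts.\\
\\
(A1) (\cite{bd1}, finite union theorem) The asymptotic dimension of a
finite union of subspaces is the maximum of their asymptotic dimensions.\\
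\\
(A2) (\cite{bd1}, infinite union theorem) Suppose that
$Y=\bigcup_\alpha Y_\alpha$, where the $Y_\alpha$ satisfy
$\asdim Y_\alpha\leq N$ uniformly. (This holds if they all embed
isometrically in one space of asymptotic dimension at most $N$.) If for
each $r$ there is $Z_r\subseteq Y$ with $\asdim Z_r\leq N$ such that the
sets $Y_\alpha\setminus Z_r$ are $r$-disjoint, then $\asdim Y\leq N$.\\
\\
(A3) (\cite{bd3}) Let a finitely generated group $G$ act by isometries on a
metric space $X$ and let $o\in X$. If $\{g\in G:d(o,go)\leq R\}$ has
asymptotic dimension at most $N$ for every $R$, then
$\asdim G\leq\asdim X+N$.\\
\\
(A4) (\cite{ds}) The asymptotic dimension of a countable group is the
supremum of that of its finitely generated subgroups. If $K$ is normal in
$G$ then $\asdim G\leq\asdim K+\asdim G/K$. The asymptotic dimension of a
virtually polycyclic group is its Hirsch length.\\

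\begin{defn}
If $G$ acts by isometries on a metric space $X$, then for $x\in X$ and
$\epsilon>0$ we write $G_\epsilon(x)$ for the subgroup generated by
$\{g\in G:d(x,gx)<\epsilon\}$.
\end{defn}

The next proposition is the key step. Although (A3) involves only one
point of $X$, the induction requires us to treat all points at once.

\begin{prop} \label{key}
Let $G$ be a finitely generated group acting by isometries on a CAT(0)
space $X$. Suppose that there are $\epsilon>0$ and $N\geq 0$ with
$\asdim G_\epsilon(x)\leq N$ for all $x\in X$. Fix $o\in X$. Then for every
$c\in X$ and $\rho\geq 0$ the subset
\[W(c,\rho)=\{\gamma\in G:d(o,\gamma c)\leq\rho\}\]
of $G$ has asymptotic dimension at most $N$.
\end{prop}
\begin{proof}
Give $G$ a left invariant word metric. We show by induction on $j\geq 0$
that the conclusion holds for all $c\in X$ and all $\rho$ with
$\rho^2<j\epsilon^2/4$. There is nothing to prove when $j=0$.

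Suppose that $\rho^2<(j+1)\epsilon^2/4$, take any $c\in X$, and put
$W=W(c,\rho)$ and $H=G_\epsilon(c)$. We partition $W$ into its
intersections with the left cosets of $H$. Each of these embeds
isometrically in $H$ by a left translation. The restriction of the word
metric to $H$ is proper and left invariant, so these pieces have asymptotic
dimension at most $N$ uniformly.

Given $r>0$, let $F$ be the finite set of elements of $G\setminus H$ with
word length at most $r$, and set
\[Z_r=\{\gamma\in W:\gamma g\in W\mbox{ for some }g\in F\}.\]
If $\gamma,\gamma'\in W$ lie in different left cosets of $H$ and are at
distance at most $r$, then $\gamma^{-1}\gamma'\in F$, so that
$\gamma\in Z_r$. Thus the pieces become $r$-disjoint on removing $Z_r$, and
by (A2) it is enough to show that $\asdim Z_r\leq N$.

For $g\in F$ let $m_g$ be the midpoint of $c$ and $gc$. As $g\notin H$ we
have $d(c,gc)\geq\epsilon$. If $\gamma$ and $\gamma g$ both lie in $W$,
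then $\gamma c$ and $\gamma gc$ are within $\rho$ of $o$ and have midpoint
$\gamma m_g$. The CAT(0) inequality gives
\[d(o,\gamma m_g)^2\leq
\frac{d(o,\gamma c)^2+d(o,\gamma gc)^2}{2}-\frac{d(c,gc)^2}{4}
\leq\rho^2-\frac{\epsilon^2}{4}.\]
If the right hand side is negative then $Z_r$ is empty. Otherwise let
$\rho'$ be its square root, so that
\[Z_r\subseteq\bigcup_{g\in F}W(m_g,\rho')
\qquad\mbox{and}\qquad(\rho')^2<j\epsilon^2/4.\]
The inductive hypothesis applies at each of the points $m_g$, and $F$ is
finite, so $\asdim Z_r\leq N$ by (A1).
\end{proof}

The number of steps in this induction grows with $\rho$, but no dimension
is lost at any of them because the union theorems take maxima. We obtain:

\begin{thm} \label{cat}
Let $G$ be a countable group acting by isometries on a CAT(0) space $X$.
Then for every $\epsilon>0$ we have
\[\asdim G\leq\asdim X+\sup_{x\in X}\asdim G_\epsilon(x).\]
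\end{thm}
\begin{proof}
We may assume that the right hand side is finite. Passing to a subgroup of
$G$ does not increase it, so by (A4) we may also assume that $G$ is
finitely generated. Now apply Proposition \ref{key} with $c=o$, followed
by (A3).
\end{proof}

Some convexity is needed here. For instance $\Z^2$ acts on the complete
bipartite graph whose vertices are the cosets of its two coordinate
subgroups. This graph is bounded and all stabilisers are cyclic, yet
$\asdim\Z^2=2$.

\subsection{Actions on complexes}

For simplicial actions the groups $G_\epsilon(x)$ lie in vertex
stabilisers. We call a simplicial complex {\bf coloured} if its vertices
are labelled so that distinct vertices of a simplex have distinct labels.

\begin{lem} \label{col}
Let $X$ be a connected coloured Euclidean simplicial complex with finitely
many shapes. There is $\epsilon>0$ such that, for every group $G$ acting on
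$X$ by colour preserving simplicial isometries and every $x\in X$, the
group $G_\epsilon(x)$ fixes a vertex.
\end{lem}
\begin{proof}
For a vertex $v$ let $\lambda_v:X\rightarrow[0,1]$ be its barycentric
coordinate. This is affine on each simplex and $X$ has the path metric. As
there are finitely many shapes, all the $\lambda_v$ are $L$-Lipschitz for a
single $L>0$. Put $\epsilon=1/(L(D+1))$, where $D=\dim X$.

Given $x$, choose $v$ with $\lambda_v(x)\geq 1/(D+1)$. If
$d(x,gx)<\epsilon$ then $\lambda_v(gx)>0$, and also
$\lambda_{gv}(gx)=\lambda_v(x)>0$. So $v$ and $gv$ are vertices of the
smallest simplex containing $gx$. They have the same colour, hence $gv=v$.
\end{proof}

\begin{co} \label{cplx}
Let $G$ be a countable group acting by cellular isometries on a CAT(0)
Euclidean polyhedral complex $X$ with finitely many shapes. If the
stabiliser of every cell has asymptotic dimension at most $N$, then
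$\asdim G\leq\asdim X+N$.
\end{co}
\begin{proof}
Colour each vertex of the barycentric subdivision by the dimension of the
corresponding cell, then apply Lemma \ref{col} and Theorem \ref{cat}.
\end{proof}

A CAT(0) cube complex of dimension $D$ has asymptotic dimension at most $D$
by \cite{wr}. Thus a countable group acting on such a complex with finite
stabilisers has asymptotic dimension at most $D$, even if the action is not
metrically proper. Cocompact actions on more general complexes were studied
by Bell in \cite{bell}. The actions that we need below are not usually
cocompact.

\section{Valuations and vertex stabilisers}

We start with the choice of valuations. In characteristic zero this is due
to Alperin and Shalen \cite{alsh}, and in positive characteristic there is
a stronger statement in \cite{but} Proposition 2.1. We include a short
proof covering both.

\begin{prop} \label{vals}
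Let $A$ be a finitely generated integral domain with field of fractions $k$
and prime ring $P$. There are finitely many discrete valuations
$\nu_1,\ldots,\nu_b$ on $k$ such that any $a\in A$ with $\nu_i(a)\geq 0$
for all $i$ is integral over $P$.
\end{prop}
\begin{proof}
Write $A=P[a_1,\ldots,a_s]$ with all $a_j\neq 0$, and let $B_j$ be the
integral closure in $k$ of $P[1/a_j,a_1/a_j,\ldots,a_s/a_j]$. This is a
normal Noetherian domain with field of fractions $k$. Hence it is the
intersection of its localisations at height one primes, these are discrete
valuation rings, and only finitely many of these primes contain $1/a_j$.
Let $\nu_1,\ldots,\nu_b$ be the valuations coming from those primes, as $j$
runs from 1 to $s$.

Suppose that $a\in A$ has $\nu_i(a)\geq 0$ for all $i$. Since
$A\subseteq B_j[a_j]$, the element $a$ also has non negative valuation at
each height one prime of $B_j$ that does not contain $1/a_j$. So $a\in B_j$
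for every $j$.

Now let $V$ be any valuation ring of $k$. Either $V$ contains $A$, or some
$a_j$ has negative valuation. In the second case choose $j$ so that this
valuation is least, and then $V$ contains $B_j$. Thus $a$ lies in every
valuation ring of $k$, which means that it is integral over $P$.
\end{proof}

Next we bound the asymptotic dimension of a group whose characteristic
polynomials are integral. The argument in characteristic zero is the
classical one using the trace form, as in \cite{alsh}. Recall that a
finitely generated field of characteristic zero contains a largest number
field.

\begin{lem} \label{int}
Let $k$ be a finitely generated field and let $H$ be a subgroup of
$GL(m,k)$. Suppose that the characteristic polynomial of each element of
$H$ has coefficients that are integral over the prime ring.\\
(i) If $k$ has positive characteristic then $H$ is locally finite, so
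$\asdim H=0$.\\
(ii) If $k$ has characteristic zero and its largest number field has degree
$d$, then for some $r\leq dm^2$ there is a homomorphism
$H\rightarrow GL(r,\Z)$ whose kernel is unipotent. Moreover
\[\asdim H\leq h(H)+\frac{dm^2(dm^2+1)}{2}.\]
\end{lem}
\begin{proof}
In case (i) all eigenvalues are roots of unity, so each element has a
unipotent power and therefore has finite order. A finitely generated
periodic linear group is finite by Schur's theorem.

In case (ii) all traces lie in the ring of integers ${\cal O}\cong\Z^d$ of
the largest number field in $k$. Choose $h_1,\ldots,h_l\in H$ forming a
basis of the $k$-span of $H$, so $l\leq m^2$, and let $M$ be the $\Z$-span
of $H$ in the ring of matrices. The additive map
\[M\rightarrow{\cal O}^l,\qquad a\mapsto(\tr(ah_1),\ldots,\tr(ah_l))\]
has kernel $J=\{a\in M:\tr(ag)=0\mbox{ for all }g\in H\}$. Thus
$M/J\cong\Z^r$ for some $r\leq dm^2$. As $\tr(g'ag)=\tr(agg')$, left
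multiplication by $H$ preserves $J$, and this gives our homomorphism.

If $g$ lies in the kernel $K$ then $g-I\in J$. Hence
$\tr(g^{j+1})=\tr(g^j)$ for all $j\geq 0$, so every positive power of $g$
has trace $m$, and $g$ is unipotent by Newton's identities. It follows from
(A4) that $\asdim K\leq h(H)$.

Finally $GL(r,\Z)$ acts metrically properly on $GL(r,\R)/O(r)$, whose
asymptotic dimension is its dimension $r(r+1)/2$ by \cite{cg}. The
inequality now follows from the extension formula in (A4).
\end{proof}

\section{Linear groups}

For a discrete valuation $\nu$ on a field $k$, with valuation ring
${\cal O}_\nu$, let ${\cal B}_\nu$ be the Bruhat--Tits building of
$SL(m,k)$. We need the following standard facts (see \cite{abbr}). It is a
CAT(0) simplicial complex of dimension $m-1$ whose chambers are all
isometric, and it is coloured by the types of its vertices. The group
$SL(m,k)$ acts by colour preserving simplicial isometries, and each vertex
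stabiliser is conjugate in $GL(m,k)$ to $SL(m,{\cal O}_\nu)$. Also
$\asdim{\cal B}_\nu\leq m-1$ by \cite{ls}, whether or not the building is
locally finite.

We can now prove Theorem \ref{main}, with an explicit constant.

\begin{thm} \label{expl}
Let $A$ be a finitely generated integral domain with field of fractions
$k$, and let $b$ be the number of valuations in Proposition \ref{vals}. Put
$r=0$ if $k$ has positive characteristic. Otherwise put $r=d(n+1)^2$, where
$d$ is the degree of the largest number field in $k$. Then every subgroup
$G$ of $GL(n,A)$ satisfies
\[h(G)\leq\asdim G\leq h(G)+bn+\frac{r(r+1)}{2}.\]
\end{thm}
\begin{proof}
The group $G$ is countable and the lower bound follows from (A4). For the
upper bound, embed $G$ in $SL(n+1,A)$ by sending $g$ to the block diagonal
matrix with blocks $g$ and $\det(g)^{-1}$. An element is unipotent exactly
when its image is, so $h(G)$ is unchanged.

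Let $G$ act diagonally on
\[X={\cal B}_{\nu_1}\times\ldots\times{\cal B}_{\nu_b},\]
where we use the buildings of $SL(n+1,k)$. With the Euclidean product
metric $X$ is CAT(0), and $\asdim X\leq bn$ because asymptotic dimension is
subadditive under products. Choose $\epsilon>0$ so that Lemma \ref{col}
holds in every factor.

Take any $x=(x_1,\ldots,x_b)\in X$ and put $H=G_\epsilon(x)$. An element
moving $x$ by less than $\epsilon$ moves each $x_i$ by less than
$\epsilon$, so $H$ fixes a vertex in every factor. Therefore each
coefficient of the characteristic polynomial of an element of $H$ lies in
every ${\cal O}_{\nu_i}$. It also lies in $A$, so it is integral over the
prime ring by Proposition \ref{vals}. Lemma \ref{int} now gives
\[\asdim G_\epsilon(x)\leq h(G)+\frac{r(r+1)}{2}.\]
This bound does not depend on $x$, so we are done by Theorem \ref{cat}.
\end{proof}

In positive characteristic we have $h(G)=0$ and we recover Theorem
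\ref{gty}. To state the general result without reference to a
representation, let $a(G)$ be the supremum of the ranks of the free abelian
subgroups of $G$.

\begin{lem} \label{nil}
A finitely generated nilpotent subgroup $U$ of any group $G$ has Hirsch
length at most $a(G)(a(G)+1)/2$.
\end{lem}
\begin{proof}
On passing to a subgroup of finite index we may assume that $U$ is torsion
free. A maximal abelian normal subgroup $M\cong\Z^a$ of $U$ is its own
centraliser in $U$. Thus $U/M$ embeds in $GL(a,\Z)$, and its image is
unipotent because $U$ is nilpotent. So $U$ has Hirsch length at most
$a+a(a-1)/2$, where $a\leq a(G)$.
\end{proof}

\begin{co} \label{equiv}
For a finitely generated linear group $G$ over any field, the following are
equivalent:\\
(i) $G$ has finite asymptotic dimension.\\
(ii) There is a bound on the ranks of the free abelian subgroups of $G$.\\
(iii) $h(G)$ is finite.\\
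In characteristic zero they are also equivalent to:\\
(iv) $G$ has finite virtual cohomological dimension.
\end{co}
\begin{proof}
As $\asdim\Z^r=r$, we have that (i) implies (ii), and (ii) implies (iii) by
Lemma \ref{nil}. The entries of finitely many generators of $G$ and their
inverses generate an integral domain $A$ with $G\leq GL(n,A)$, so (iii)
implies (i) by Theorem \ref{expl}. The equivalence of (iii) and (iv) is
Theorem \ref{as}.
\end{proof}

\subsection{Applications}

We first return to the groups considered in \cite{but}.

\begin{co}
Let $G$ be a finitely generated linear group. If $G$ has no unipotent
element of infinite order (for instance if it lies in a compact Lie group),
or if $G$ has a finite dimensional classifying space, then $G$ has finite
asymptotic dimension. In particular $G$ coarsely embeds in a finite product
of locally finite trees.
\end{co}
\begin{proof}
In the first case $h(G)=0$, and in the second $a(G)$ is at most the
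dimension of the classifying space. The last statement follows from
\cite{dr}.
\end{proof}

As asymptotic dimension cannot increase under a coarse embedding, Corollary
\ref{equiv} also lets us pass from geometry back to algebra.

\begin{co}
Let $G$ be a finitely generated linear group. If $\Z^r$ coarsely embeds in
$G$ for every $r$, then $\Z^r$ is a subgroup of $G$ for every $r$. Moreover,
among finitely generated linear groups in characteristic zero, having
finite virtual cohomological dimension is a quasi-isometry invariant.
\end{co}

The same characterisation holds in Lie groups which need not be linear.

\begin{co}
A finitely generated subgroup $G$ of a Lie group with finitely many
components, discrete or not, has finite asymptotic dimension if and only if
$a(G)$ is finite.
\end{co}
\begin{proof}
Only the sufficiency needs proof. By dropping to a finite index subgroup we
may assume that the Lie group is connected. The kernel of the adjoint
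representation on $G$ is then central, so it has asymptotic dimension at
most $a(G)$. Any finitely generated unipotent subgroup of
$\mathrm{Ad}(G)$ is the image of a finitely generated nilpotent subgroup of
$G$, obtained by lifting generators. Hence $h(\mathrm{Ad}(G))$ is finite by
Lemma \ref{nil}, and we conclude by Corollary \ref{equiv} and (A4).
\end{proof}

We finish with the example promised in the introduction. The form
$q=x^2+y^2-3z^2$ is anisotropic over $\Q$, so $G_0=SO(q,\Z)$ is a cocompact
lattice in $SO(q,\R)$. It is still anisotropic over $\Q(t)$, so
$SO(q,\Q(t))$ has no non trivial unipotent element. Let $u$ be the rotation
about the $z$-axis with cosine $(1-t^2)/(1+t^2)$ and sine $2t/(1+t^2)$, and
put $G=\langle G_0,u\rangle$. Embed $\Q(t)$ in $\R$ by taking $t$ to be any
real transcendental number.

By cocompactness, for each $\delta\in G_0$ we can choose $\delta'\in G_0$
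so that $\delta'u\delta$ lies in a fixed compact subset of $SO(q,\R)$.
These elements also have bounded displacement in the building of any
discrete valuation on $\Q(t)$, because $G_0$ fixes the standard vertex.
However there are infinitely many of them. Indeed if
$\delta_1'u\delta_1=\delta_2'u\delta_2$ and $\gamma=\delta_2\delta_1^{-1}$,
then $u\gamma u^{-1}$ does not depend on $t$. Putting $t=0$ shows that
$\gamma$ commutes with $u$, so it lies in the finite subgroup of $G_0$
preserving the $z$-axis.

Thus the action of $G$ on the product of this symmetric space with finitely
many buildings is never metrically proper, and its orbit maps are not
coarse embeddings. We do not know whether every finitely generated linear
group with $h(G)$ finite has some other action, on a finite dimensional
CAT(0) space, which is metrically proper.

\begin{thebibliography}{99}

\bibitem{abbr} P.~Abramenko and K.\,S.~Brown, {\it Buildings: theory and
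applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem{alsh} R.\,C.~Alperin and P.\,B.~Shalen, {\it Linear groups of
finite cohomological dimension}, Invent. Math. {\bf 66} (1982), 89--98.

\bibitem{bell} G.~Bell, {\it Asymptotic properties of groups acting on
complexes}, Proc. Amer. Math. Soc. {\bf 133} (2005), 387--396.

\bibitem{bd1} G.~Bell and A.~Dranishnikov, {\it On asymptotic dimension of
groups}, Algebr. Geom. Topol. {\bf 1} (2001), 57--71.

\bibitem{bd2} G.~Bell and A.~Dranishnikov, {\it On asymptotic dimension of
groups acting on trees}, Geom. Dedicata {\bf 103} (2004), 89--101.

\bibitem{bd3} G.~Bell and A.~Dranishnikov, {\it A Hurewicz-type theorem for
asymptotic dimension and applications to geometric group theory}, Trans.
Amer. Math. Soc. {\bf 358} (2006), 4749--4764.

\bibitem{but} J.\,O.~Button, {\it Aspects of non positive curvature for
linear groups with no infinite order unipotents}, arXiv:1811.00898.

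\bibitem{cg} G.~Carlsson and B.~Goldfarb, {\it On homological coherence of
discrete groups}, J. Algebra {\bf 276} (2004), 502--514.

\bibitem{dou} S.~Douba, {\it Proper CAT(0) actions of unipotent-free linear
groups}, Proc. Amer. Math. Soc.

\bibitem{dr} A.~Dranishnikov, {\it On hypersphericity of manifolds with
finite asymptotic dimension}, Trans. Amer. Math. Soc. {\bf 355} (2003),
155--167.

\bibitem{ds} A.~Dranishnikov and J.~Smith, {\it Asymptotic dimension of
discrete groups}, Fund. Math. {\bf 189} (2006), 27--34.

\bibitem{gty} E.~Guentner, R.~Tessera and G.~Yu, {\it A notion of geometric
complexity and its application to topological rigidity}, Invent. Math.
{\bf 189} (2012), 315--357; and {\it Discrete groups with finite
decomposition complexity}, Groups Geom. Dyn. {\bf 7} (2013), 377--402.

\bibitem{ls} U.~Lang and T.~Schlichenmaier, {\it Nagata dimension,
quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not.
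(2005), no.~58, 3625--3655.

\bibitem{mat} D.~Matsnev, {\it The Baum--Connes conjecture and proper group
actions on affine buildings}, arXiv preprint, 2007.

\bibitem{sap} M.~Sapir, {\it A Higman embedding preserving asphericity},
J. Amer. Math. Soc. {\bf 27} (2014), 1--42.

\bibitem{wr} N.~Wright, {\it Finite asymptotic dimension for CAT(0) cube
complexes}, Geom. Topol. {\bf 16} (2012), 527--554.

\bibitem{yu} G.~Yu, {\it The Novikov conjecture for groups with finite
asymptotic dimension}, Ann. of Math. {\bf 147} (1998), 325--355.

\end{thebibliography}
\end{document}
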